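\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\NNNN}{\NN^\NN}
\newcommand{\oiNN}{\{0,1\}^\NN}
\newcommand{\Pioi}{\Pi^0_1}
\newcommand{\leT}{\leq_{\mathrm{T}}}
\newcommand{\nleT}{\nleq_{\mathrm{T}}}
\newcommand{\lT}{<_{\mathrm{T}}}
\newcommand{\geT}{\geq_{\mathrm{T}}}
\newcommand{\gT}{>_{\mathrm{T}}}
\newcommand{\eqT}{\equiv_{\mathrm{T}}}
\newcommand{\zw}{0^{(\omega)}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\title{There is no least base for a cone of minimal covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Jockusch and Shore used pseudojump inversion to prove that every
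  real $A\geT\zw$ is a minimal cover in the Turing degrees.  No
  arithmetical real can replace $\zw$ here, so one may ask whether
  $\zw$ is the least base of a cone of minimal covers.  We show that
  it is not, and that no least base exists.  Call a real
  \emph{dominant} if it computes a function which dominates all
  arithmetical functions.  We prove the following join theorem.  If
  $A$ is dominant and $Z\leT A$ is not arithmetical, then there is a
  dominant $B$ such that $A\eqT B\oplus Z$ and $A$ is a minimal cover
  of $B$.  Thus every sufficiently fast-growing function is a minimal
  cover.  It also follows that, below any dominant degree, the
  arithmetical degrees are exactly the common lower bounds of the
  maximal degrees.
\end{abstract}

\tableofcontents

\section{Introduction}

Our point of departure is a theorem about the pseudojump operators
$J_e(X)=X\oplus W_e^X$.

\begin{thm}[Pseudojump Inversion Theorem, due to Jockusch and Shore
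  \protect{\cite[Theorem 2.1]{jo-sh-1}}]\label{thm:pjinv}
  If $A\geT0'$ and $e\in\NN$, then $A\eqT J_e(B)$ for some real $B$.
\end{thm}

Jananthan and Simpson \cite{ja-si}, and later Cintioli \cite{cintioli},
have studied how much can be demanded of $B$ in this theorem and in
the Join Theorem of Posner and Robinson \cite{po-ro}.  We shall ask
instead how little can be demanded of $A$.  We do this for the best
known application of these theorems, which concerns minimal covers.

A real $A$ is a \emph{minimal cover of} $B$ if $B\lT A$ and there is
no $X$ with $B\lT X\lT A$.  It is a \emph{minimal cover} if it is a
minimal cover of some $B$.  Jockusch \cite{jockusch} deduced from
$\Sigma^0_4$ determinacy that all reals of sufficiently high Turing
degree are minimal covers.  Harrington and Kechris \cite{ha-ke} showed
that it is enough to compute Kleene's $\mathcal{O}$.  Jockusch and
Shore then extended Theorem \ref{thm:pjinv} and the Join Theorem into
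the transfinite, and applied them to the operator given by Sacks's
minimal degree construction \cite{sacks-min}.  This gave the next two
results.

\begin{thm}[due to Jockusch and Shore \cite{jo-sh-2}]\label{thm:cone}
  Every real $A\geT\zw$ is a minimal cover.
\end{thm}

\begin{thm}[due to Jockusch and Shore \cite{jo-sh-2}]\label{thm:js-join}
  If $Z$ is not arithmetical, then $B\oplus Z$ is a minimal cover of
  $B$ for some real $B$.
\end{thm}

In the opposite direction there is an older theorem.

\begin{thm}[due to Jockusch and Soare \cite{jo-so}]\label{thm:noncover}
  None of the reals $0^{(n)}$, $n\in\NN$, is a minimal cover.
\end{thm}

To discuss the gap between Theorems \ref{thm:cone} and
\ref{thm:noncover} we need some terminology.

\begin{dfn}\label{dfn:main}
  Let $A$ be a real.
  \begin{enumerate}
  \item $A$ is a \emph{base} if every real $X\geT A$ is a minimal
    cover.
  \item $A$ is \emph{dominant} if there is a function $d\leT A$ which
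    dominates every arithmetical function $f$, i.e., $d(x)\ge f(x)$
    for all but finitely many $x$.
  \end{enumerate}
\end{dfn}

So $\zw$ is a base, and no arithmetical real is a base.  Is $\zw$ the
least base?  If it were, we would have a very simple order-theoretic
definition of the Turing degree of true arithmetic.  We know of no
earlier example of a base which does not compute $\zw$.  Note that the
hypothesis $A\geT\zw$ cannot be weakened in the inversion theorem for
$\omega$-REA operators, from which Theorem \ref{thm:cone} is derived,
because the $\omega$-jump is one of these operators.

Our main result is the following common strengthening of Theorems
\ref{thm:cone} and \ref{thm:js-join}.

\begin{thm}[Join Theorem for minimal covers]\label{thm:main}
  Let $A$ be dominant, and let $Z\leT A$ be nonarithmetical.  Then
  there is a dominant real $B$ such that $A\eqT B\oplus Z$ and $A$ is
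  a minimal cover of $B$.
\end{thm}

In particular, every dominant real is a base.  It follows that there
is no least base, and that $\zw$ is not even minimal among the bases.
In fact there are two bases whose only common lower bounds are the
arithmetical reals.

The paper is arranged as follows.  In \S2 we collect some facts about
dominant reals.  In \S3 we draw the consequences of Theorem
\ref{thm:main} for bases, for the definability of the arithmetical
degrees, and for special $\Pioi$ classes.  In \S4 we define an
arithmetical hierarchy of restrictions on the initial segments of $B$.
In \S5 we use these restrictions in a finite injury argument which
proves Theorem \ref{thm:main}.

\begin{rem}
  Our proof uses neither determinacy nor the results of
  \cite{jo-sh-2}, but it has several debts.  The use of $e$-splittings
  is due to Spector \cite{spector}.  We maximize $e$-states in the
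  manner of Friedberg \cite{friedberg}, as is done in the minimal
  degree constructions of Sacks \cite{sacks-min} and Yates
  \cite{yates}.  As in \cite{jo-sh-2}, each requirement works inside a
  tree which is a few jumps more complicated than the tree before it.
  The new feature is that no operator is fixed in advance and then
  inverted.  As a result, a wrong guess at $0^{(n)}$ does no harm to
  the requirements of higher priority.  This is what allows us to do
  without $\zw$.
\end{rem}

We end this section with our notational conventions.

A \emph{real} is a point of $\NNNN$, and sets are identified with
their characteristic functions.  We write $\NN^\ast$ for the set of
finite strings of natural numbers, $|\rho|$ for the length of $\rho$,
and $X\res n$ for the initial segment of $X$ of length $n$.  The
initial segment relation is written $\rho\subseteq\mu$ for strings and
$\rho\subset X$ for reals.  Two strings are \emph{incompatible} if
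neither is an initial segment of the other.

Let $\la\Phi_e\mid e\in\NN\ra$ be a standard enumeration of the Turing
functionals.  We regard them as uniformly recursive monotone maps
$\Phi_e:\NN^\ast\to\NN^\ast$, and we put
$\Phi_e(X)=\bigcup_n\Phi_e(X\res n)$.  Thus $Y\leT X$ if and only if
$Y=\Phi_e(X)$ for some $e$.  Strings $\rho$ and $\mu$ are
\emph{$e$-split} if $\Phi_e(\rho)$ and $\Phi_e(\mu)$ are incompatible.
In that case any extension of $\rho$ and any extension of $\mu$ are
also $e$-split.

\section{Dominant reals}

This section contains three lemmas.  The first two are proved by
standard methods; see Knight, Lachlan and Soare \cite{kls} for the
connection between domination and upper bounds for the arithmetical
sets.  The first lemma says that a dominant real can find, in the
limit, a program for each finite jump.  Moreover it never has to try a
program which is not total.

\begin{lem}\label{lem:guess}
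  Let $A$ be dominant.  Let $f_k$, $k\in\NN$, be total functions such
  that $f_k$ is recursive in $0^{(2k+2)}$ uniformly in $k$.  Then
  there are total functions $f_{k,v}$, recursive in $A$ uniformly in
  $k$ and $v$, and there is an $A$-recursive function $v(k,s)$, such
  that for each $k$ the limit $v(k)=\lim_sv(k,s)$ exists and
  $f_{k,v(k)}=f_k$.  In particular, $A$ computes every arithmetical
  real.
\end{lem}

\begin{proof}
  Let $d\leT A$ dominate all arithmetical functions.  Put
  $D_{0,v}=\emptyset$.  Let $D_{n+1,v}$ be the set of $x$ such that the
  $x$th oracle program, with oracle $D_{n,v}$ and input $x$, halts
  within $\max(v,d(x))$ steps.  For the oracle $0^{(n)}$ the halting
  time, taken to be $0$ in case of divergence, is an arithmetical
  function of $x$.  If $v$ is large, it is therefore bounded by
  $\max(v,d(x))$ for all $x$.  By induction on $n$ we see that
  $D_{n,v}=0^{(n)}$ for all sufficiently large $v$.

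  To compute $f_{k,v}(x)$, run the given program for $f_k(x)$ with
  oracle $D_{2k+2,v}$ for $\max(v,d(x))$ steps, and output $0$ if it
  has not halted.  As before, $f_{k,v}=f_k$ for all sufficiently large
  $v$.  Let $v(k)$ be least such that $f_{k,v}=f_k$ for all $v\ge
  v(k)$.

  Let $v(k,s)$ be the least $v\le s$ such that the strings
  $f_{k,w}\res s$ for $v\le w\le s$ are all equal.  For $s\ge v(k)$ we
  have $v(k,s)\le v(k)$.  If $v(k)>0$ then $f_{k,v(k)-1}\ne
  f_{k,v(k)}$, so $v(k,s)\ge v(k)$ for all large $s$.  Hence
  $\lim_sv(k,s)=v(k)$.
\end{proof}

Clearly $\zw$ is dominant, every real which computes a dominant real
is dominant, and no dominant real is arithmetical.  On the other hand,
dominance does not force a real to compute any particular
nonarithmetical real.

\begin{lem}\label{lem:avoid}
  For any countable set of nonarithmetical reals, there is a dominant
  real which computes none of them.
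\end{lem}

\begin{proof}
  A condition is a pair $(\rho,h)$ where $\rho\in\NN^\ast$ and $h$ is
  an arithmetical function.  Call $\mu\supseteq\rho$ \emph{allowed} by
  $(\rho,h)$ if $\mu(x)\ge h(x)$ whenever $|\rho|\le x<|\mu|$.  Then
  $(\mu,g)$ extends $(\rho,h)$ if $\mu$ is allowed and $g\ge h$
  everywhere.  We build a sequence of conditions, each extending the
  last, such that the union $d$ of the strings is infinite and each
  arithmetical function is majorized by one of the functions $h$.
  Then $d$ is dominant.

  For each $Z$ in the given set and each $e$ we include the following
  step.  If the current condition $(\rho,h)$ allows some $\mu$ with
  $\Phi_e(\mu)\not\subset Z$, pass to $(\mu,h)$.  This gives
  $\Phi_e(d)\ne Z$.  If there is no such $\mu$, then again
  $\Phi_e(d)\ne Z$, since otherwise we could compute $Z$ from $h$ by
  searching through the allowed strings.
\end{proof}

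The last lemma is the argument behind Theorem \ref{thm:noncover}.

\begin{lem}[Jockusch and Soare \cite{jo-so}]\label{lem:absorb}
  If $A$ is a minimal cover of $B$ and $0^{(n)}\leT A$, then
  $0^{(n)}\leT B$.
\end{lem}

\begin{proof}
  Otherwise let $m\le n$ be least such that $0^{(m)}\nleT B$.  Then
  $A\eqT B\oplus0^{(m)}$, and $0^{(m)}$ is recursively enumerable in
  $B$.  This contradicts the relativization to $B$ of the fact that no
  recursively enumerable degree is minimal \cite{soare}.
\end{proof}

\section{Bases, maximal degrees, and $\Pioi$ classes}

In this section we take Theorem \ref{thm:main} for granted and see
what it yields.  First we answer the question about bases.

\begin{thm}\label{thm:bases}
  \mbox{}
  \begin{enumerate}
  \item Every dominant real is a base.
  \item For every dominant $A$ there is an infinite sequence of bases
    \[A=A_0\gT A_1\gT A_2\gT\cdots\]
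    in which each $A_n$ is a minimal cover of $A_{n+1}$.  In
    particular this holds for $A=\zw$.
  \item There are two bases whose common Turing lower bounds are
    exactly the arithmetical reals.
  \item There is no base of least Turing degree.
  \end{enumerate}
\end{thm}

\begin{proof}
  Taking $Z=A$ in Theorem \ref{thm:main}, we see that every dominant
  real is a minimal cover of a dominant real.  Part 2 follows by
  iteration, once we have part 1.  And part 1 holds because the
  dominant reals are closed upward under $\leT$.

  For part 3, let $A$ be dominant.  By Lemma \ref{lem:avoid} there is
  a dominant $C$ which computes no nonarithmetical $Z\leT A$.  By
  Lemma \ref{lem:guess} both $A$ and $C$ compute all arithmetical
  reals.

  For part 4, a least base would be $\leT0^{(n)}$ for some $n$, by
  part 3.  Then $0^{(n)}$ would be a minimal cover, contrary to Theorem
  \ref{thm:noncover}.
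\end{proof}

Next we show that the arithmetical degrees have a simple definition,
without parameters, in the partial ordering of the degrees below any
dominant degree.

\begin{thm}\label{thm:coatoms}
  Let $A$ be dominant and let $Z\leT A$.  Then $Z$ is arithmetical if
  and only if $Z\leT B$ for every $B$ of which $A$ is a minimal cover.
\end{thm}

\begin{proof}
  One direction follows from Lemmas \ref{lem:guess} and
  \ref{lem:absorb}.  For the other, if $Z$ is not arithmetical, take
  $B$ as in Theorem \ref{thm:main}.  Since $B\lT A\eqT B\oplus Z$, we
  have $Z\nleT B$.
\end{proof}

As in \cite{ja-si}, one may ask whether $B$ can be found in a
prescribed special $\Pioi$ class, i.e., a nonempty $\Pioi$ class
without recursive members.  Recall from \cite{ja-si} that $P$ has the
\emph{Pseudojump Inversion Property} if, whenever $C\geT0'$ and
$e\in\NN$, some $X\in P$ satisfies $C\eqT J_e(X)\eqT X\oplus0'$.

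\begin{thm}\label{thm:classes}
  Let $P\subseteq\oiNN$ be a special $\Pioi$ class, and let $A$ and
  $Z$ be as in Theorem \ref{thm:main}.
  \begin{enumerate}
  \item If $P$ has the Pseudojump Inversion Property, then the real
    $B$ of Theorem \ref{thm:main} can be found in $P$.
  \item If $X'\eqT X\oplus0'$ for all $X\in P$, then $A$ is not a
    minimal cover of any member of $P$.
  \end{enumerate}
\end{thm}

\begin{proof}
  By Lemmas \ref{lem:guess} and \ref{lem:absorb}, any $B$ of which $A$
  is a minimal cover computes $0'$.  Hence $B'\gT B\oplus0'$, which
  proves part 2.  For part 1, choose $e$ with $W_e^X=\emptyset$ for all
  $X$.  The hypothesis then says that $P$ meets every Turing degree
  $\ge0'$, and the conclusion of Theorem \ref{thm:main} depends only
  on the degree of $B$.
\end{proof}

Part 1 applies to the class of completions of Peano Arithmetic and to
all classes of positive measure \cite[\S\S3,5]{ja-si}.  Part 2 applies
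to the class of \cite[\S6]{ja-si}, and to the class with the Join
Property constructed in \cite{cintioli}.

\begin{rem}
  In Theorem \ref{thm:main} it is not enough to assume that $A$
  computes every arithmetical real.  Indeed, the arithmetical degrees
  have a minimal upper bound (Sacks \cite{sacks-perfect}), and by Lemma
  \ref{lem:absorb} a minimal upper bound is not a minimal cover.  Nor
  is it enough that $A$ computes a function dominating all
  $0^{(n)}$-recursive functions for one fixed $n$, since the same
  minimal upper bound does this for each $n$.  We have not determined
  whether every base is dominant, or even whether every base computes
  $0'$.
\end{rem}

\section{Plays and advisers}

In this section we set up the restrictions under which $B$ will be
built.  None of the definitions mentions $A$ or $Z$.

A \emph{state} is a finite subset of $\NN$.  For a state $\alpha$ we
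write
\[
  \alpha\res k=\alpha\cap\{0,\ldots,k-1\},\qquad
  \alpha^{+e}=(\alpha\res e)\cup\{e\}.
\]
We write $\alpha\le_k\beta$ if either $\alpha\res k=\beta\res k$ or
the least number on which $\alpha$ and $\beta$ differ belongs to
$\beta$.  Thus $\le_k$ is the lexicographic comparison of the first
$k$ bits.  It is a linear preordering with $2^k$ classes, and
$\alpha\le_k\beta$ implies $\alpha\le_j\beta$ for all $j\le k$.  We
shall often use the following fact.
\begin{equation}\label{eq:squeeze}
  \text{If }\sigma\le_k\alpha\le_k\beta\text{ and }
  \sigma\res k=\beta\res k,\text{ then }\alpha\res k=\beta\res k.
\end{equation}

A \emph{move} is a triple $(\mu,\sigma,n)$ where $\mu\in\NN^\ast$,
$\sigma$ is a state, and $n\in\NN$.  We call $\mu$ the \emph{guess} of
the move.  A \emph{play} is a finite sequence of moves.  We identify
moves with natural numbers by a recursive bijection, so that plays are
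strings and infinite sequences of moves are reals.  When the sequence
is understood, we write $(\mu_t,\sigma_t,n_t)$ for its move at
position $t$, and we refer to it as move $t$.

A \emph{record at level $k$} is a triple $r_k=(\ell_k,\tau_k,\alpha_k)$
where $\ell_k\in\NN$, $\tau_k\in\NN^\ast$, and
$\alpha_k\subseteq\{0,\ldots,k-1\}$.  An \emph{adviser at level $k$}
is any total function $a_k:\NN\to\NN$.  By a fixed recursive coding we
regard $a_k$ as answering three kinds of questions.
\begin{itemize}
\item Given $t\in\NN$, it returns a number $h_k(t)$.
\item Given records $r_0,\ldots,r_{k-1}$ and a triple
  $(q,\rho,\beta)$ consisting of a play, a string and a state, it
  returns a pair of plays.
\item Given records $r_0,\ldots,r_k$ and a play $p$, it returns a pair
  $(e,q)$ consisting of a number and a play.
\end{itemize}

Given records and advisers, we now define sets of plays $V_k$ and
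$U_k$ by recursion on $k$.  Let $U_{-1}$ be the set of all plays.

\begin{dfn}[forks]\label{dfn:fork}
  A \emph{continuation} of $(q,\rho,\beta)$ at level $k$ is a play
  $q'\in U_{k-1}$ such that $q\subseteq q'$, and $\rho\subseteq\mu_t$
  and $\sigma_t\le_k\beta$ whenever $|q|\le t<|q'|$.  A \emph{fork}
  for $(q,\rho,\beta)$ at level $k$ is a pair of continuations which
  are $k$-split.
\end{dfn}

\begin{dfn}[the set $V_k$]\label{dfn:V}
  Move $t$ of a play is \emph{bound by} $(k,i)$ if $t\ge\ell_k$ and
  $i\in\alpha_k$ and $\sigma_t\res(i+1)=\alpha_k\res(i+1)$.  Let $V_k$
  be the set of $p\in U_{k-1}$ such that the following hold whenever
  $\ell_k\le t<|p|$.
  \begin{enumerate}
  \item[(V1)] $\tau_k\subseteq\mu_t$ and $\sigma_t\le_k\alpha_k$.
  \item[(V2)] $n_t\ge h_k(t)$.
  \item[(V3)] If move $t$ is bound by $(k,i)$ and $t<u<|p|$, then
    either $\mu_t\subseteq\mu_u$ or $\mu_t$ and $\mu_u$ are $i$-split.
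  \end{enumerate}
\end{dfn}

\begin{dfn}[exits]\label{dfn:exit}
  The following notions are all at level $k$.
  \begin{enumerate}
  \item A number $e$ is \emph{open} if $e<k$ and $e\notin\alpha_k$ and
    $\alpha_k^{+e}\le_j\alpha_j$ for all $j<k$.
  \item Move $t$ is \emph{$e$-isolated} in a play $q$ if
    $\ell_k\le t<|q|$, the guesses $\mu_t$ and $\mu_{|q|-1}$ are
    $e$-split, and $\mu_t$ and $\mu_u$ are $i$-split whenever
    $t<u<|q|$ and $i\in\alpha_k\res e$.  This implies $t<|q|-1$.
  \item An \emph{exit} from a nonempty play $p$ is a pair $(e,q)$ such
    that $e$ is open, $p\subseteq q\in V_k$, and move $|p|-1$ is
    $e$-isolated in $q$.  The empty play has no exits.
  \item Such an exit is \emph{dead} if there is no fork for
    $(q,\mu_{|p|-1},\alpha_k^{+e})$.
  \end{enumerate}
\end{dfn}

\begin{dfn}[the set $U_k$]\label{dfn:U}
  A play $p$ is \emph{flagged} at level $k$ if the answer of $a_k$ to
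  $r_0,\ldots,r_k,p$ is an exit from $p$.  Let $U_k$ be the set of
  $p\in V_k$ such that no initial segment of $p$, including $p$
  itself, is flagged at level $k$.
\end{dfn}

Whatever the advisers may be, these definitions have the following
immediate consequences.
\begin{itemize}
\item We have $U_k\subseteq V_k\subseteq U_{k-1}$, and these sets are
  closed under initial segments.
\item If $p\in U_{k-1}$ and $|p|\le\ell_k$, then $p\in U_k$.
\item Membership in $V_k$ and $U_k$, and the properties of being a
  fork, an exit, or a flagged play, are recursive in
  $a_0,\ldots,a_k$, uniformly in $k$ and the records.
\end{itemize}
Deadness is not on the last list.  It enters only through the next
definition.

\begin{dfn}[correct advisers]\label{dfn:correct}
  Given $a_0,\ldots,a_{k-1}$, we say that $a_k$ is \emph{correct} if
  the following hold for all choices of records.
  \begin{enumerate}
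  \item[(C1)] $h_k$ dominates every $0^{(k)}$-recursive function.
  \item[(C2)] If there is a fork for $(q,\rho,\beta)$ at level $k$,
    then the answer of $a_k$ is such a fork.
  \item[(C3)] If there is a dead exit from $p$ at level $k$, then the
    answer of $a_k$ is a dead exit from $p$.  Otherwise $p$ is not
    flagged at level $k$.
  \end{enumerate}
\end{dfn}

\begin{lem}\label{lem:correct}
  There are advisers $f_0,f_1,\ldots$ such that $f_k$ is correct given
  $f_0,\ldots,f_{k-1}$, and $f_k$ is recursive in $0^{(2k+2)}$
  uniformly in $k$.
\end{lem}

\begin{proof}
  Suppose we have $f_0,\ldots,f_{k-1}$.  Then $U_{k-1}$ is recursive
  in $0^{(2k)}$, uniformly in the records.  Let $h_k(t)$ be the
  greatest value returned on input $t$ by any of the first $t$
  programs with oracle $0^{(k)}$, or $0$ if none of them halts.  This
  satisfies (C1) and is recursive in $0^{(2k+1)}$.  With the same
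  oracle we can decide whether a given triple has a fork, and find one
  if so.  This gives (C2).

  The notion of a dead exit depends only on the records, $U_{k-1}$ and
  $h_k$, so it is recursive in $0^{(2k+1)}$.  Using $0^{(2k+2)}$ we
  decide whether there is a dead exit from $p$.  If so, we return one.
  If not, we return $(0,p)$, which is never an exit from $p$.  This
  gives (C3).  All of these steps are uniform in $k$.
\end{proof}

\section{A priority argument}

In this section we prove Theorem \ref{thm:main}.  Fix a dominant real
$A$ and a nonarithmetical real $Z\leT A$.  Let $f_k$ be the advisers
of Lemma \ref{lem:correct}, and let $f_{k,v}$ and $v(k,s)$ be given by
Lemma \ref{lem:guess}.  We shall construct a dominant $B\leT A$ such
that
\begin{itemize}
\item $\Phi_k(B)\ne Z$ for all $k$, and
\item for all $e$, if $X=\Phi_e(A)$ is a real then $X\leT B$ or
  $A\leT B\oplus X$.
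\end{itemize}

Here is the idea.  The real $B$ is an infinite list of guesses at
initial segments of $A$.  Infinitely many guesses are honest, and in
between we make finite detours consisting of other guesses.  If $e$
belongs to the state of a move, this is a promise that the guess, if
false, can be exposed by comparing its image under $\Phi_e$ with $X$.
If enough such promises are made, then $A\leT B\oplus X$.  If not, we
want the relevant guesses never to contradict $X$, so that $X\leT B$.

Level $k$ tries to make $\Phi_k(B)\ne Z$ by taking a detour along one
branch of a fork.  If no fork lies above the honest guess, then
$\Phi_k(B)$ is finite or arithmetical, which is just as good.  A
detour may make promises only for those $e$ for which its guesses are
$e$-split from $A$.  So level $k$ begins with the empty state, and
raises its state when a splitting appears.

The difficulty is that there may then be forks above the honest side
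of the splitting but none above the false side.  We anticipate this by
means of dead exits.  A guess with a dead exit is forbidden in all
detours of lower priority.  If an honest guess has a dead exit, we
take that exit as a detour, so that the side without forks is the
honest one.

We now give the construction in full.  At the beginning of stage $s$
we have a play $p_s$, a number $m$, and for each $k<m$ a record
$r_k=(\ell_k,\tau_k,\alpha_k)$ and a number $v_k$.  The adviser at
level $k$ is $a_k=f_{k,v_k}$.  All notions from \S4 refer to the
current records and advisers.  We start with $p_0=\la\ra$ and $m=0$.

\medskip

Stage $s$.  Let $p^+$ be obtained by appending to $p_s$ the move
\[
  \bigl(A\res s,\ \alpha_{m-1},\ \max_{j<m}h_j(|p_s|)\bigr),
\]
or the move $(A\res s,\emptyset,0)$ if $m=0$.  We call it the
\emph{honest move} of stage $s$.  A level $k<m$ \emph{requires
  attention} if one of the following holds.
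\begin{enumerate}
\item[(1)] $v_k\ne v(k,s)$.
\item[(2)] $p^+$ is flagged at level $k$.
\item[(3)] At level $k$ there are an open $e$ and a move $t$ which is
  $e$-isolated in $p^+$.
\end{enumerate}
Let $k$ be the least level which requires attention, or $k=m$ if there
is none.  We say that level $k$ \emph{acts}.  We define $p_{s+1}$ and
a state $\beta$ according to the first applicable case below.  To
\emph{follow} a fork means to let $p_{s+1}$ be the first of its two
branches $q$ such that $\Phi_k(q)\not\subset Z$.  There is such a
branch, because the two are $k$-split.

Case 1: $k=m$ or (1) holds.  Set $v_k=v(k,s)$ and $\beta=\emptyset$.
Ask the new adviser $a_k$ about $(p^+,A\res s,\beta)$.  If the answer
is a fork for this triple, follow it.  Otherwise let $p_{s+1}=p^+$.

Case 2: (2) holds.  Let $(e,q)$ be the exit from $p^+$ supplied by
$a_k$.  Let $\beta=\alpha_k^{+e}$ and $p_{s+1}=q$.

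Case 3: (3) holds.  Take the least such pair $e,t$ and let
$\beta=\alpha_k^{+e}$.  Ask $a_k$ about $(p^+,\mu_t,\beta)$.  If the
answer is a fork for this triple, follow it.  Otherwise let
$p_{s+1}=p^+$.

In all cases we finish the stage by setting
$r_k=(|p_{s+1}|,A\res s,\beta)$, discarding the levels $>k$, and
setting $m=k+1$.

\medskip

Let $B=\bigcup_sp_s$.  The advisers are total and uniformly recursive
in $A$, and $Z\leT A$.  Hence every stage terminates and $B\leT A$.

Our first lemma makes no assumption about the correctness of the
advisers.

\begin{lem}\label{lem:invariants}
  At the beginning of each stage $s$ the following hold.
  \begin{enumerate}
  \item[(i)] For $k<m$ we have $\ell_k\le|p_s|$ and
    $\tau_k\subseteq A\res s$, and $\alpha_k\le_j\alpha_j$ for all
    $j<k$.
  \item[(ii)] $p_s\in U_{m-1}$.
  \item[(iii)] If $j<m$ and move $u$ of $p_s$ is bound by $(j,i)$,
    then either it is an honest move or $\mu_u$ and $A\res s$ are
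    $i$-split.
  \end{enumerate}
  Moreover, if level $k$ acts at stage $s$ then $p^+\in U_{k-1}$.  If
  in addition $k<m$, then $p^+\in V_k$, as defined at the beginning of
  the stage.
\end{lem}

\begin{proof}
  Clauses (i)--(iii) are trivial for $s=0$.  Assume them for $s$.

  The play $p^+$ satisfies (V1)--(V3) at every level $j<m$.  By (ii)
  we need only check the instances which involve the new move.  Here
  (V1) follows from (i), (V2) holds by the choice of the move, and
  (V3) follows from (iii), since earlier honest guesses are initial
  segments of $A\res s$.  Thus $p^+\in U_{j-1}$ implies $p^+\in V_j$.
  If also $j<k$, then $p^+$ is not flagged at level $j$, so
  $p^+\in U_j$ by (ii).  The last two assertions of the lemma follow
  by induction on $j$.

  We now verify (i)--(iii) for $s+1$.  Clause (i) holds because
  $\beta$ is either $\emptyset$ or $\alpha_k^{+e}$ for an open $e$.
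  In every case $p_{s+1}\in U_{k-1}$, and the new $\ell_k$ is
  $|p_{s+1}|$, so (ii) holds.

  As for (iii), no move of $p_{s+1}$ is bound by the new record at
  level $k$.  For $j<k$, the moves of $p^+$ are covered by the
  induction hypothesis or are honest.  So let $|p^+|\le u<|p_{s+1}|$,
  and suppose that move $u$ is bound by $(j,i)$ with $j<k$.  Then
  $i<j$ and $i\in\alpha_j$ and
  $\sigma_u\res(i+1)=\alpha_j\res(i+1)$.  It suffices to show that
  $\mu_u$ and $A\res s$ are $i$-split.  Below, $\alpha_k$ denotes the
  state at the beginning of the stage.
  \begin{itemize}
  \item In Case 1 we have $\sigma_u\le_k\emptyset$, so
    $i\notin\sigma_u$.  Thus there is no such $u$.
  \item In Case 2 we have $\sigma_u\le_k\alpha_k\le_j\alpha_j$, so
    $\alpha_k\res(i+1)=\alpha_j\res(i+1)$ by (\ref{eq:squeeze}).
    Hence $i\in\alpha_k$, and in particular $i\ne e$.  If $i>e$, then
    $e$ is the least number on which $\alpha_k^{+e}$ and $\alpha_j$
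    differ, and it belongs to $\alpha_k^{+e}$.  Since $e<j$, this
    contradicts the openness of $e$.  So $i\in\alpha_k\res e$.  The
    honest move of stage $s$ is $e$-isolated in $p_{s+1}$, so
    $A\res s$ and $\mu_u$ are $i$-split.
  \item In Case 3 we have $\sigma_u\le_k\beta\le_j\alpha_j$, so
    $i\in\beta=(\alpha_k\res e)\cup\{e\}$ by (\ref{eq:squeeze}).  Move
    $t$ is $e$-isolated in $p^+$, whose last guess is $A\res s$.
    Hence $\mu_t$ and $A\res s$ are $i$-split.  Since
    $\mu_t\subseteq\mu_u$, so are $\mu_u$ and $A\res s$.\qedhere
  \end{itemize}
\end{proof}

\begin{lem}\label{lem:finite}
  Each level $k$ acts for a last time, at some stage $s_k$, and
  $s_0<s_1<\cdots$.  From the end of stage $s_k$ onward, the records
  and advisers at levels $j\le k$ do not change, and $a_j=f_j$.
\end{lem}

\begin{proof}
  Assume the lemma for the levels below $k$.  At stage $s_{k-1}+1$ (or
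  stage $0$, if $k=0$) we have $m=k$, so level $k$ acts.  After this,
  level $k$ is never discarded, and it acts whenever it requires
  attention.  Since $v(k,s)$ converges, it acts only finitely often by
  Case 1, and after the last such action we have $v_k=v(k)$, i.e.,
  $a_k=f_k$.  Each later action replaces $\alpha_k$ by
  $\alpha_k^{+e}$ for some $e<k$ with $e\notin\alpha_k$.  This is a
  strict increase with respect to $\le_k$, so there are fewer than
  $2^k$ later actions.
\end{proof}

From now on, unless we say otherwise, $\ell_k$, $\tau_k$, $\alpha_k$,
$h_k$, $V_k$, $U_k$ denote the final values.  By Lemma
\ref{lem:invariants}(ii), every initial segment of $B$ belongs to
every $U_k$.  Thus the moves of $B$ satisfy (V1)--(V3) at all levels.

\begin{lem}\label{lem:dominant}
  $B$ is dominant.
\end{lem}

\begin{proof}
  The function $t\mapsto n_t$ is recursive in $B$.  By (V2) it
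  dominates each $h_k$, so by (C1) it dominates every arithmetical
  function.
\end{proof}

\begin{lem}\label{lem:Z}
  $Z\nleT B$.
\end{lem}

\begin{proof}
  Fix $k$ and let $s=s_k$.  We claim that either a fork is followed at
  stage $s$, or there is no fork for $(p_{s+1},\tau_k,\alpha_k)$ at
  level $k$.  Note that $\tau_k=A\res s$ and $\alpha_k=\beta$.  Also,
  by Lemma \ref{lem:finite} the advisers used in the action at stage
  $s$ are $f_0,\ldots,f_k$.
  \begin{itemize}
  \item In Case 1 the claim follows from (C2).
  \item In Case 2 the exit $(e,p_{s+1})$ from $p^+$ is dead, by (C3).
    Since the last guess of $p^+$ is $A\res s$, this says exactly that
    there is no fork for $(p_{s+1},A\res s,\beta)$.
  \item In Case 3, consider the record which level $k$ had at the
    beginning of stage $s$.  Let $p=p^+\res(t+1)$.  By Lemma
    \ref{lem:invariants} we have $p^+\in V_k$, so $(e,p^+)$ is an exit
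    from $p$.  But $t<|p^+|-1$, so $p$ is an initial segment of
    $p_s\in U_k$ and is therefore not flagged.  By (C3) the exit
    $(e,p^+)$ is not dead.  Thus there is a fork for
    $(p^+,\mu_t,\beta)$, and by (C2) we follow one.
  \end{itemize}
  This proves the claim.

  If a fork is followed, then $\Phi_k(B)\ne Z$.  Suppose then that
  there is no fork for $(p_{s+1},\tau_k,\alpha_k)$ and that
  $\Phi_k(B)=Z$.  By (V1), each $B\res n$ with $n\ge\ell_k$ is a
  continuation of this triple.  Hence, for every continuation $q$, the
  string $\Phi_k(q)$ is compatible with all of the strings
  $\Phi_k(B\res n)$, so $\Phi_k(q)\subset Z$.  We can therefore compute
  $Z(x)$ by searching for a continuation $q$ with $|\Phi_k(q)|>x$.
  This search is recursive in $U_{k-1}$, which is arithmetical.  So $Z$
  is arithmetical, a contradiction.
\end{proof}

\begin{lem}\label{lem:minimal}
  For every real $X\leT A$, either $X\leT B$ or $A\leT B\oplus X$.
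\end{lem}

\begin{proof}
  Let $X=\Phi_e(A)$.  By Lemma \ref{lem:invariants}(i) the states
  $\alpha_j$ for $j>e$ are nonincreasing with respect to $\le_{e+1}$.
  So $\alpha_j\res(e+1)$ is eventually constant.  Let $k>e$ be least
  such that $\alpha_j\res(e+1)=\alpha_k\res(e+1)$ for all $j\ge k$.
  Call move $t$ of $B$ \emph{good} if $t\ge\ell_k$ and
  $\sigma_t\res(e+1)=\alpha_k\res(e+1)$.  The set of good moves is
  recursive in $B$.  For each $j\ge k$ the honest move of stage
  $s_j+1$ has state $\alpha_j$, so it is good.  Thus arbitrarily long
  initial segments of $A$ occur as guesses of good moves.

  Suppose first that $e\in\alpha_k$.  Then every good move $t$ is
  bound by $(k,e)$.  Applying (V3) to $t$ and a later honest move, we
  see that either $\mu_t\subset A$ or $\Phi_e(\mu_t)\not\subset X$.
  So for good $t$ we have $\mu_t\subset A$ if and only if
  $\Phi_e(\mu_t)\subset X$.  It follows that $A\leT B\oplus X$.

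  Suppose now that $e\notin\alpha_k$.  We check that $e$ is open at
  level $k$.  For $j\le e$ we have $\alpha_k^{+e}\res j=\alpha_k\res
  j$, so $\alpha_k^{+e}\le_j\alpha_j$.  For $e<j<k$, the choice of $k$
  shows that the least number $i$ on which $\alpha_k$ and $\alpha_j$
  differ satisfies $i\le e$ and $i\in\alpha_j$.  If $i<e$, then $i$ is
  also the least number on which $\alpha_k^{+e}$ and $\alpha_j$
  differ.  If $i=e$, then $\alpha_k^{+e}=\alpha_j\res(e+1)$.  Either
  way $\alpha_k^{+e}\le_j\alpha_j$.  So $e$ is open.

  We claim that $\Phi_e(\mu_t)\subset X$ for every good $t$.  If not,
  fix a good $t$ for which this fails.  Choose a stage $s>s_k$ so
  large that $t<|p_s|$ and $\mu_t$ and $A\res s$ are $e$-split.  Let
  $p^+$ be the play formed at that stage.  Let $t'$ be the greatest
  number such that $t\le t'<|p^+|$ and $\mu_t\subseteq\mu_{t'}$.  Then
  $\mu_{t'}$ and $A\res s$ are $e$-split.  Now let $t'<u<|p^+|$ and
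  $i\in\alpha_k\res e$.  Move $t$ is bound by $(k,i)$ and
  $\mu_t\not\subseteq\mu_u$, so by (V3) the guesses $\mu_t$ and
  $\mu_u$ are $i$-split.  Hence so are $\mu_{t'}$ and $\mu_u$.  We have
  shown that move $t'$ is $e$-isolated in $p^+$.  Thus level $k$
  requires attention at stage $s$, and some level $\le k$ acts.  This
  is impossible because $s>s_k$, and the claim is proved.

  By the claim, $X$ is the union of the strings $\Phi_e(\mu_t)$ for
  good $t$.  Therefore $X\leT B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  We have $B\leT A$, and $B$ is dominant by Lemma \ref{lem:dominant}.
  By Lemma \ref{lem:Z} we have $Z\nleT B$, so $B\lT A$.  Lemma
  \ref{lem:minimal} with $X=Z$ gives $A\eqT B\oplus Z$.  Finally, if
  $B\lT X\leT A$, then Lemma \ref{lem:minimal} gives
  $A\leT B\oplus X\eqT X$.  So $A$ is a minimal cover of $B$, Q.E.D.
\end{proof}

\end{document}
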